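\documentclass[11pt]{article}

\usepackage{fullpage}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{times}
\usepackage{algorithm}
\usepackage{algpseudocode}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathrm{Prob}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Isolating Automata and a Superlinear Lower Bound\\ for Laws of
Symmetric Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
  We show that every nontrivial word of length $L$ in a free group acts
  nontrivially on some set of $O(L^{14/15}\log^4L)$ points. Equivalently,
  the word lies outside a subgroup of that index. It follows that every
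  law of the symmetric group $S_n$, or of the alternating group $A_n$,
  has length $\Omega(n^{15/14}/\log^5n)$. The best earlier bounds known
  to us are Buskin's, namely $L/2+2$ and $2n-O(1)$. Our result gives a
  negative answer to the question whether the symmetric groups have laws
  of linear length.

  The proof constructs small \emph{isolating automata}, loosely resembling those in
  the noncommutative identity test of Arvind, Mukhopadhyay and
  Srinivasan. We cut the word into pieces and build an automaton in which
  the runs on these pieces share most of their states, while the first
  and last state of every run are private to it. Periodic pieces are
  handled by counting modulo small primes. The remaining pieces are
  handled by a counter whose increments are chosen using Banaszczyk's
  vector balancing theorem.
\end{abstract}

\section{Introduction}\label{intro}

A nontrivial element $w$ of a free group is a \emph{law} of a group $\Gamma$
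if every substitution of elements of $\Gamma$ for the generators sends $w$ to
the identity. Let $\alpha(n)$ be the length of a shortest law of the
symmetric group $S_n$. Conversely, given $w$, let $D(w)$ be the least $n$
such that $w$ is not a law of $S_n$. This is also the least index of a
subgroup that does not contain $w$. The maximum of $D(w)$ over words of
length at most $L$ is the \emph{divisibility function} of the free group,
one of the basic measures of its residual finiteness \cite{Bou10,BM11}.

If $w$ is reduced and has length $L$, then a path with $L$ edges that
spells $w$ can be completed to an action on $L+1$ points. Hence
$D(w)\le L+1$. Buskin \cite{Bus09} improved this to $D(w)\le L/2+2$, which
gives $\alpha(n)\ge 2n-O(1)$. In the other direction, after work of
Gimadeev and Vyalyi \cite{GV10} and of Bou-Rabee and McReynolds
\cite{BM11}, Kozma and Thom \cite{KT16} constructed laws of $S_n$ of length
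$\exp(O(\log^4n\log\log n))$. The lower bound has stayed linear; see
\cite{KT16,Ebe17,BT19} for discussion. To our knowledge it has been open
whether $\alpha(n)/n$ tends to infinity.

Much more is known when inverses are absent. Robson \cite{Rob96} showed
that two distinct \emph{positive} words of length $L$ are separated by
permutations of $O(\sqrt L)$ points. Xu and Regan \cite{XR26} recently
improved the lower bound for that problem. If the transitions need not be
permutations, then $L^{1/3+o(1)}$ states suffice by a result of Chase
\cite{Cha20}, and the exponent has now been lowered to $1/4$ \cite{Sep26}.
These upper bounds rest on counting the position in the input modulo a
small number. That is not available in a free group, where $x^{-1}$ must
undo whatever $x$ did. For instance, a word in the commutator subgroup
returns every abelian counter to its starting value.

In this paper we break the linear bound for arbitrary group words. We prove
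that
\[
D(w)=O(L^{14/15}\log^4L),\qquad\mbox{and hence}\qquad
\alpha(n)=\Omega(n^{15/14}/\log^5n).
\]
The implied constants are absolute. In particular they do not depend on the
number of generators. We do not claim that the exponents are optimal, and
the gap to the quasipolynomial upper bound on $\alpha(n)$ remains large.

A related use of automata is the identity test for sparse noncommutative
polynomials due to Arvind, Mukhopadhyay and Srinivasan \cite{AMS08}. They
substitute the transition matrices of an automaton for the variables, and
they choose the automaton so that it \emph{isolates} one monomial. The
contribution of that monomial then cannot be cancelled. Their automata are
counters modulo a prime that divides none of a short list of integers. We
use a loosely analogous notion inside a single group word. The objects that we
isolate are moments of the run: we arrange that certain states are visited
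only once, so that the run can never find its way back to its start. The
choice of a prime from \cite{AMS08} is used for the periodic parts of the
word. For the other parts we need a counter that is designed for the word
at hand, and its construction is the main new step.

We also borrow several other ideas. Automata with partial injective
transitions are the folded graphs of Stallings \cite{Sta83}. Steering a long
walk by choosing a suitable covering graph is the method of Borodin, Ruzzo
and Tompa \cite{BRT92} for lower bounds on universal traversal sequences.
They use two-sheeted covers and linear algebra modulo $2$, whereas we use
integer covers and discrepancy theory \cite{Ban98,LSV86}. Revealing random
permutations one transition at a time follows Broder and Shamir
\cite{BS87}.

\section{Isolating automata over the free group}\label{iso}

We first give an informal account of the construction. Cut $w$ into pieces.
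Suppose that one automaton can read every piece, along a run that begins and
ends at dead-end states of its own. Joining these dead ends in order gives
an automaton that reads $w$ and does not return to its start. So the task is
to let the middles of the runs overlap heavily while their ends stay apart.

A long periodic piece can be wound around a short cycle. For the aperiodic
pieces, we place the runs at random in a random automaton that is so small
that a typical transition is used about $C$ times. We then attach an integer
counter. It is designed to rise just after each run begins, to stay high,
and to fall just before the run ends. States with a low counter value are
then rarely visited, and they can serve as the dead ends. A counter with
\emph{real} increments and this behaviour is easy to write down. Rounding the
increments to integers introduces errors of only about $\sqrt C$, so about
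$\sqrt C$ counter values suffice. We save a factor $C$ and pay back a factor
$\sqrt C$.

\subsection{Preliminaries}\label{prelim}

Fix a finite set $X$ of at least two generators. A \emph{letter} is an
element of $X\cup X^{-1}$. A word is \emph{reduced} if no letter is followed
by its inverse. We write $z[i..j]$ for the factor of $z$ that occupies
positions $i,\ldots,j$. Logarithms are to base $2$.

An \emph{automaton} is a set of states together with a partial injective map
$\delta_x$ on the states for each $x\in X$. The letter $x^{-1}$ acts by the
inverse partial map. We draw an edge labelled $x$ from $v$ to $\delta_x(v)$;
reading $x^{-1}$ crosses such an edge backwards. Thus a labelled graph is an
automaton exactly when each letter can be read in at most one way from each
state. The path followed while reading a word is a \emph{run}. A \emph{leaf}
is a state from which exactly one letter can be read. A partial injection of
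a finite set extends to a permutation. Hence, if an automaton with $n$ states
has a run on $w$ whose first and last states differ, then $D(w)\le n$.

A word $y_1\cdots y_m$ has \emph{period} $P\ge1$ if $y_i=y_{i+P}$ whenever
$1\le i\le m-P$. A period of a word is a period of each of its factors and of
its inverse. We use the theorem of Fine and Wilf in both of its usual forms.

\begin{fact}[\cite{FW65}]\label{finewilf}
  A word with periods $P$ and $P'$ and length at least $P+P'-1$ has period
  $\gcd(P,P')$. Two infinite words with periods $P$ and $P'$ that agree in
  their first $P+P'$ letters are equal.
\end{fact}

Given a positive integer $p$, we call a word \emph{aperiodic} if it has no
period at most $p$. Such a word has more than $p$ letters. A \emph{window}
is an aperiodic word of length exactly $2p$.

\begin{lemma}\label{filler}
  If a word of length at least $2p$ has no window as a factor, then it has
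  a period at most $p$.
\end{lemma}

\begin{proof}
  Consider two consecutive factors of length $2p$, with least periods
  $P,P'\le p$. Their overlap has length $2p-1$, so it has period
  $g=\gcd(P,P')$. The overlap contains a full period of each factor, and $g$
  divides $P$ and $P'$. Hence both factors have period $g$, and $P=P'=g$. So
  all factors of length $2p$ have the same least period, and it is a period
  of the whole word.
\end{proof}

\subsection{Isolation and gluing}\label{gluing}

\begin{definition}\label{isolates}
  An automaton \emph{isolates} a list $z_1,\ldots,z_N$ of nonempty reduced
  words if it has a run on each $z_a$ such that the first and last states of
  these runs are $2N$ distinct leaves.
\end{definition}

The list may contain repetitions. If two automata isolate two lists, then
their disjoint union isolates the combined list.

\begin{lemma}\label{glue}
  Let $w=z_1\cdots z_N$ be reduced. If an automaton with $n$ states isolates
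  $z_1,\ldots,z_N$, then $D(w)\le n$.
\end{lemma}

\begin{proof}
  For each $a<N$, merge the last state of the run on $z_a$ with the first
  state of the run on $z_{a+1}$. The merged state can read the inverse of
  the last letter of $z_a$ and the first letter of $z_{a+1}$. These letters
  differ because $w$ is reduced, so the result is an automaton. It reads $w$
  from the first state of the first run to the last state of the last run,
  and these two states are distinct.
\end{proof}

\subsection{Construction of automata for periodic words}\label{periodic}

The next lemma isolates a word at a cost that depends on the number of its
windows, and only logarithmically on its length.

\begin{lemma}\label{cycles}
  Let $z=s_0f_1s_1\cdots f_ms_m$ be a reduced word, with $m\ge0$. Suppose
  that each $s_i$ is a window and that no $f_i$ has a window as a factor.
  Then $z$ is isolated by an automaton with $O((m+1)\,p\log|z|)$ states.
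\end{lemma}

\begin{proof}
  Call $f_i$ \emph{long} if $|f_i|\ge9p$. By Lemma~\ref{filler}, a long
  $f_i$ has a period $P_i\le p$. Choose a multiple $p_i$ of $P_i$ with
  $8p\le p_i<9p$, and put $j_i=\lfloor|f_i|/p_i\rfloor\ge1$. Since
  $j_i(j_i+1)\le|z|^2$, some prime $q_i=O(\log|z|)$ does not divide
  $j_i(j_i+1)$. Put $c_i=q_ip_i$, and let $f_i'$ be the prefix of $f_i$ of
  length $|f_i|\bmod c_i$. The residue of $j_i$ modulo $q_i$ lies between
  $1$ and $q_i-2$, so
  \begin{equation}\label{residue}
    8p\le|f_i'|<c_i-8p.
  \end{equation}
  Replace each long $f_i$ by $f_i'$. This preserves its first and last
  letters, so the resulting word $z'$ is reduced.

  Draw $z'$ as a path in the Cayley tree of the free group. For a long
  $f_i$, the two-sided periodic extension of $f_i'$ with period $P_i$ is
  reduced. It therefore traces an oriented line $A_i$ in the tree, through
  the stretch of the path that spells $f_i'$. This line meets the path in a
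  segment $[a_i,b_i]$. The segment contains neither all of $s_{i-1}$ nor all
  of $s_i$, because windows do not have period $P_i$. So $a_i$ is a vertex
  of the stretch $s_{i-1}$ other than its first, and $b_i$ is a vertex of
  the stretch $s_i$ other than its last. In particular the $a_i$ are
  distinct, the $b_i$ are distinct, and none of them is an end of the path.

  Extend $[a_i,b_i]$ along $A_i$, by $2p$ edges before $a_i$ and by enough
  edges after $b_i$ to reach total length $c_i$. By (\ref{residue}), the
  second extension also has at least $2p$ edges. Let $K$ be the union of the
  path and all the extensions. It is a subtree of the Cayley tree, and hence
  an automaton.

  We claim that the extensions end in distinct leaves of $K$. Each extension
  leaves the path at once, so extensions from different vertices are
  disjoint. Two extensions start at the same vertex only if $b_i=a_j$, in
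  which case one goes forwards along $A_i$ and the other backwards along
  $A_j$. Suppose that they share their first $2p$ edges. By
  Fact~\ref{finewilf}, $A_i$ and $A_j$ are then the same line with opposite
  orientations. But the path arrives at $b_i$ forwards along $A_i$ and
  leaves it forwards along $A_j$, so it would backtrack. Thus the two
  extensions share fewer than $2p$ edges, and the claim follows.

  For each long $f_i$, merge the two ends of the extended segment. Since
  $P_i$ divides $c_i$ and $A_i$ is reduced, the two letters readable from
  the merged state are different. We obtain an automaton in which the
  segment has become a cycle of length $c_i$. The word $f_i$ is read by
  going around this cycle some number of times and then reading $f_i'$. So
  the automaton reads $z$ between the two ends of the path, and these are
  still distinct leaves. Each window and each short $f_i$ contributes $O(p)$
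  states, and each long $f_i$ contributes at most $c_i=O(p\log|z|)$.
\end{proof}

\section{Construction of automata with a counter}\label{counter}

We turn to words that have many windows near both ends. Nothing is assumed
about their middles. Fix positive integers $p$ and $r\le\ell$.

\begin{definition}\label{block}
  A \emph{block} is a reduced word $z$ of length at most $\ell$, together
  with two sets $J^+$ and $J^-$ of $p$ positions each, such that:
  \begin{itemize}
  \item[(B1)] $J^+$ lies among the first $r$ positions, $J^-$ lies among the
    last $r$ positions, and every element of $J^+$ precedes every element of
    $J^-$;
  \item[(B2)] if $j<j'$ both lie in $J^+$, or both lie in $J^-$, then
    $z[j..j']$ is aperiodic.
  \end{itemize}
\end{definition}

Throughout this section $N,k,C$ and $\Lambda\ge2$ are positive integers with
\begin{equation}\label{params}
\begin{gathered}
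  N\ell\le Ck,\qquad p\ge24000\,\Lambda^2C,\qquad
  k\ge\max(20\ell^2,\;2pr\ell),\\
  C\ge\Lambda,\qquad 2^\Lambda\ge\max(2N\ell,\;k|X|).
\end{gathered}
\end{equation}
We are given a list $z_1,z_2,\ldots$ of at most $N$ blocks, with position
sets $J_a^\pm$. Our aim is to isolate the list using roughly $k\sqrt C+rN$
states.

\subsection{Runs in a random automaton}\label{random}

Let $H$ be the automaton with states $\{1,\ldots,k\}$ whose transitions
$\delta_x$ are independent uniformly random permutations. Choose states $v_a$
uniformly, independently of each other and of $H$. Let $\gamma_a$ be the run
on $z_a$ from $v_a$. For every fixed $H$, the state of $\gamma_a$ at a given
time is uniform, and the edge crossed at a given step is uniform among the
$k$ edges with the appropriate label.

We may reveal the transitions of $H$ as they are needed. A step is
\emph{free} if its transition has not yet been revealed. If at most $e$ edges
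have been revealed, then the target of a free step is uniform on a set of at
least $k-e$ states. Suppose that a free step lands on a state not seen
before. Then the next step is free as well, because the word being read is
reduced. Let $S_a$ be the event that $\gamma_a$ visits no state twice. These
remarks give
\begin{equation}\label{simple}
  \Prob[S_a\mbox{ fails}]\le\frac{\ell^2}{k-\ell}\le\frac1{10}.
\end{equation}

For an interval $I$ of positions of $z_a$, let $\gamma_a[I]$ be the set of
edges crossed at the steps in $I$. The next lemma is the only place where
(B2) is used.

\begin{lemma}\label{overlap}
  Let $b\ne a$, and let $J$ be $J_b^+$ or $J_b^-$. Let $Z$ be the number of
  $j\in J$ such that step $j$ of $\gamma_b$ crosses an edge of
  $\gamma_a[I]$. Then $\E[1_{S_a}Z^2]\le6p|I|/k$.
\end{lemma}

\begin{proof}
  For $j\in J$, let $T_j$ be the event that $S_a$ holds and step $j$ of
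  $\gamma_b$ crosses an edge of $\gamma_a[I]$. Then $\Prob[T_j]\le|I|/k$.

  Now let $j<j'$ lie in $J$, and put $y=z_b[j..j']$. This word is aperiodic
  and has length at most $r$. Fix $i\in I$. Given $H$ and $v_a$, at most one
  value of $v_b$ makes step $j$ of $\gamma_b$ cross the same edge as step
  $i$ of $\gamma_a$. Hence $\Prob[T_j\cap T_{j'}]\le\frac1k\sum_{i\in
  I}\theta_i$, where $\theta_i$ is the probability, over $H$ and $v_a$, of
  the following event: $S_a$ holds, and there is a run on $y$ whose first
  edge is the $i$-th edge of $\gamma_a$ and whose last edge is in
  $\gamma_a[I]$.

  To estimate $\theta_i$, reveal $\gamma_a$ first and assume $S_a$. Then
  reveal the run on $y$. There are two ways for the event to occur.

  The first is that no step of the run is free. The run then moves
  monotonically along the simple path $\gamma_a$. So either $y$ occurs in
  $z_a$ inside $I$ and starts at $i$, or $y^{-1}$ occurs inside $I$ and ends
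  at $i$. Two occurrences of an aperiodic word start more than $p$ apart.
  Hence $y$ and $y^{-1}$ each occur at most $(|I|-|y|)/p+1\le|I|/p$ times
  inside $I$, if they occur at all. This case is therefore possible for at
  most $2|I|/p$ values of $i$.

  The second is that some step is free. Then some free step must land on a
  state seen before, since otherwise the run never comes back to
  $\gamma_a$. At most $\ell+1+r\le3\ell$ states are ever seen, and at most
  $2\ell\le k/2$ edges are revealed. So this has probability at most
  $6r\ell/k\le3/p$.

  It follows that $\Prob[T_j\cap T_{j'}]\le5|I|/(kp)$. Summing over the $p$
  diagonal terms and the fewer than $p^2$ ordered pairs gives the lemma.
\end{proof}

\subsection{A counter with real increments}\label{real}

We name the edge from $v$ to $\delta_x(v)$ by the pair $(v,x)$, and we work
in the Euclidean space with one coordinate for each such pair. Let $e_a(i)$
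be the unit vector of the edge crossed at step $i$ of $\gamma_a$, with a
minus sign if the edge is crossed backwards. Put
\[
  \chi_a(I)=\sum_{i\in I}e_a(i),\qquad \chi_a(t)=\chi_a(\{1,\ldots,t\}).
\]
A vector $\varphi$ defines a counter that adds $\varphi(v,x)$ when the edge
$(v,x)$ is crossed forwards and subtracts it when the edge is crossed
backwards. During the first $t$ steps of $\gamma_a$, this counter changes by
$\ip{\varphi}{\chi_a(t)}$. We would like the change to follow the profile
\[
  g_a(t)=\frac{|J_a^+\cap\{1,\ldots,t\}|-|J_a^-\cap\{1,\ldots,t\}|}{p},
  \qquad 0\le t\le|z_a|.
\]
By (B1), $g_a$ takes values in $[0,1]$, it vanishes at $t=0$ and at
$t=|z_a|$, and it equals $1$ for $r\le t\le|z_a|-r$. The times outside this
last range are called the \emph{low times} of $z_a$. There are at most $2r$
of them.

We let every block contribute the increments that it wants for itself,
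centred to have mean zero. That is, we define
\[
  F_b=\frac1p\Big(\sum_{j\in J_b^+}e_b(j)-\sum_{j\in J_b^-}e_b(j)\Big),
  \qquad \mu_b=\E[F_b\mid H],\qquad \varphi=\sum_b(F_b-\mu_b).
\]
Every coordinate of $\mu_b$ has absolute value at most $2/k$.

A \emph{dyadic interval} of $z_a$ is an interval
$\{u2^s+1,\ldots,(u+1)2^s\}$, with integers $u,s\ge0$, that is contained in
$\{1,\ldots,|z_a|\}$. Since $2^\Lambda\ge2\ell$, every position lies in at
most $\Lambda$ dyadic intervals. Also, every prefix $\{1,\ldots,t\}$ is a
disjoint union of at most $\Lambda$ of them.

\begin{lemma}\label{realcounter}
  For each $a$, with probability at least $8/10$, the event $S_a$ holds and
  \begin{equation}\label{profile}
    |\ip{\varphi}{\chi_a(t)}-g_a(t)|\le\tfrac15
    \qquad\mbox{for all }0\le t\le|z_a|.
  \end{equation}
\end{lemma}

\begin{proof}
  If $S_a$ holds, then the edges of $\gamma_a$ are distinct, so
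  $\ip{F_a}{\chi_a(t)}=g_a(t)$. Also
  $|\ip{\mu_a}{\chi_a(t)}|\le2\ell/k\le1/10$. It remains to control
  \[
    \xi(I)=\sum_{b\ne a}\ip{F_b-\mu_b}{\chi_a(I)}
  \]
  when $I$ is a prefix. Given $H$ and $v_a$, which determine $S_a$, the terms
  of this sum are independent and have mean zero. On $S_a$ we have
  $|\ip{F_b}{\chi_a(I)}|\le(Z^++Z^-)/p$, where $Z^\pm$ are the two counts of
  Lemma~\ref{overlap}. Therefore, for every interval $I$,
  \[
    \E[1_{S_a}\xi(I)^2]\le\sum_{b\ne a}\E[1_{S_a}\ip{F_b}{\chi_a(I)}^2]
    \le N\cdot\frac{4}{p^2}\cdot\frac{6p|I|}{k}=\frac{24N|I|}{kp}.
  \]
  By the Cauchy--Schwarz inequality,
  $\max_t\xi(\{1,\ldots,t\})^2\le\Lambda\sum_I\xi(I)^2$, where $I$ runs over
  the dyadic intervals. Their total length is at most $\Lambda\ell$. Hence
  \[
    \E\big[1_{S_a}\max_t\xi(\{1,\ldots,t\})^2\big]
    \le\frac{24\Lambda^2N\ell}{kp}\le\frac{24\Lambda^2C}{p}\le\frac1{1000}.
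  \]
  By Markov's inequality, the probability that $S_a$ holds and some prefix
  has $|\xi|>1/10$ is at most $1/10$. Together with (\ref{simple}), this
  proves the lemma.
\end{proof}

We need two further properties of the runs. A \emph{coincidence} for $z_a$
consists of an end of $\gamma_a$ (first or last), an index $b\ne a$, and a
low time of $z_b$ at which $\gamma_b$ is in the state at that end.

\begin{lemma}\label{outcome}
  There is a choice of $H$ and of the states $v_a$ for which every edge lies
  on at most $6C$ of the runs, and for which at least $6/10$ of the blocks
  are \emph{good}. Here $z_a$ is good if it satisfies $S_a$ and
  (\ref{profile}) and has at most $40rN/k$ coincidences.
\end{lemma}

\begin{proof}
  Given $H$, the number of runs through a fixed edge is a sum of independent
  indicators with mean at most $N\ell/k\le C$. By the Chernoff bound
  \cite[Theorem 4.4]{MU05}, it exceeds $6C$ with probability at most
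  $2^{-6C}$. So the probability that some edge is overloaded is at most
  $k|X|2^{-6C}\le2^{-5\Lambda}\le1/10$.

  The expected number of coincidences for $z_a$ is at most $2\cdot N\cdot
  2r/k$. So it exceeds $40rN/k$ with probability at most $1/10$.

  By Lemma~\ref{realcounter}, for each $a$ the probability that $z_a$ is good
  and that no edge is overloaded is at least $6/10$. Averaging over $a$
  completes the proof.
\end{proof}

\subsection{A counter with integer increments}\label{integer}

The following rounding lemma combines a theorem of Banaszczyk \cite{Ban98}
with an argument of Lov\'asz, Spencer and Vesztergombi \cite{LSV86}. The
derivation is recalled in the appendix. What matters for us is that the
error is governed by the columns, however long the rows may be.

\begin{lemma}\label{round}
  Let $A$ be a real matrix with at most $2^\Lambda$ rows, whose columns have
  Euclidean norm at most $B$. For every real vector $y$ there is an integer
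  vector $\psi$ with $\|A(y-\psi)\|_\infty=O(B\sqrt\Lambda)$.
\end{lemma}

Fix the choice given by Lemma~\ref{outcome}. Let $A$ be the matrix whose rows
are the vectors $\chi_a(I)$, where $z_a$ is good and $I$ is a dyadic interval
of $z_a$. It has at most $2N\ell\le2^\Lambda$ rows. Its entries are $0$ and
$\pm1$, because good runs are simple paths. Each column has at most
$6C\Lambda$ nonzero entries, so we may take $B=\sqrt{6C\Lambda}$. A prefix is
a union of at most $\Lambda$ dyadic intervals. Hence there is a number
$\Delta=O(\Lambda^2\sqrt C)$ such that every real vector $y$ has an integer
approximation $\psi$ with
\[
  |\ip{y-\psi}{\chi_a(t)}|\le\Delta\qquad\mbox{for all good $z_a$ and all $t$.}
\]
Put $R=\lceil\max(\Delta,\,400rN/k)\rceil$ and apply this to $y=10R\varphi$.
By (\ref{profile}), we obtain an integer vector $\psi$ with
\begin{equation}\label{intprofile}
  |\ip{\psi}{\chi_a(t)}-10R\,g_a(t)|\le3R
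  \qquad\mbox{for all good $z_a$ and all $t$.}
\end{equation}

Now attach the counter $\psi$ to $H$. The new automaton has states
$(v,h)\in\{1,\ldots,k\}\times\Z$ and transitions
\[
  (v,h)\ \mapsto\ (\delta_x(v),\,h+\psi(v,x)).
\]
These maps are bijections. We call $h$ the \emph{height} of the state. For
each good block choose $h_a\in\{1,\ldots,R\}$ uniformly and independently,
and let $\widetilde\gamma_a$ be the run on $z_a$ from $(v_a,h_a)$. At time
$t$ it lies over $\gamma_a$, at height $h_a+\ip{\psi}{\chi_a(t)}$. From
(\ref{intprofile}) we read off three facts.
\begin{itemize}
\item[(H1)] All heights along $\widetilde\gamma_a$ lie in $(-3R,14R]$.
\item[(H2)] The two ends of $\widetilde\gamma_a$ have height at most $4R$.
\item[(H3)] At every time that is not low, the height is more than $7R$.
\end{itemize}

Say that a good block $z_a$ is \emph{spoilt} if an end of
$\widetilde\gamma_a$ lies on $\widetilde\gamma_b$ for some good $z_b$ with
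$b\ne a$. By (H2) and (H3), this can happen only at a low time of $z_b$. So
it requires a coincidence for $z_a$ at which the two heights also agree. For
a given coincidence, the heights agree for exactly one value of $h_b-h_a$,
and so with probability at most $1/R$. Hence $z_a$ is spoilt with probability
at most $40rN/(kR)\le1/10$.

Thus for some choice of the $h_a$, at least $9/10$ of the good blocks are not
spoilt. These are more than half of all the blocks. Keep only the states and
edges on their runs. By (H1), at most $17Rk$ states remain. An end of one of
these runs lies on no other run. It occurs only once on its own run, since
$\gamma_a$ is a simple path. So the ends are distinct leaves, and we have
isolated more than half of the list with
$17Rk=O(k\Lambda^2\sqrt C+rN)$ states.

The blocks left over again form a list of at most $N$ blocks, so we can
repeat the construction with the same parameters. Since $N<2^\Lambda$, no
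block is left after $\Lambda$ rounds. Taking the disjoint union of the
automata, we arrive at the main result of this section.

\begin{theorem}\label{blocks}
  Under the conditions (\ref{params}), every list of at most $N$ blocks is
  isolated by an automaton with
  $O\big(\Lambda(k\Lambda^2\sqrt C+rN)\big)$ states.
\end{theorem}

\section{The separating automaton}\label{main}

We now put the two constructions together. Let $w$ be a nonempty reduced word
of length at most $L$. Because $D(w)\le L+1$, we may assume that $L$ exceeds
any fixed constant. After discarding unused generators we may also assume that
$2\le|X|\le L$. Set
\[
  \Lambda=\lceil2\log L\rceil,\qquad
  G=\Big\lfloor\tfrac1{30}\big(L/\Lambda^{10}\big)^{1/15}\Big\rfloor,\qquad
  C=G^2,\qquad p=24000\,\Lambda^2C,
\]
\[
  r=Gp^2,\qquad \ell=Gr,\qquad N=\lceil2L/\ell\rceil,\qquad
  k=\lceil3L/C\rceil.
\]
Let us check (\ref{params}). Since $24000^5<30^{15}$, we have
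\[
  2pr\ell=2G^3p^5=2\cdot24000^5\Lambda^{10}G^{13}\le2L/G^2\le k.
\]
Next, $20\ell^2=20G^4p^4\le2G^3p^5\le k$, because $p\ge10G$. For large $L$ we
have $C\ge\Lambda$ and $\ell\le k\le L$. Therefore $N\ell\le3L\le Ck$, and
both $2N\ell$ and $k|X|$ are at most $L^2\le2^\Lambda$. We also have
$4p\le L$.

The construction is outlined in Algorithm~1, and the details follow.

\begin{algorithm}
\caption{Construction of the separating automaton}
\begin{algorithmic}[1]
\Procedure{Separate}{$w$}
  \State Conjugate $w$ so that it begins and ends with a window.
  \State Choose a maximal family of disjoint windows, including these two.
  \State Cut out at most one block from each stretch of $\ell$ positions.
  \State Isolate all the blocks together. \Comment{Theorem~\ref{blocks}}
  \State Isolate each remaining factor. \Comment{Lemma~\ref{cycles}}
  \State Join the runs in order. \Comment{Lemma~\ref{glue}}
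\EndProcedure
\end{algorithmic}
\end{algorithm}

There are at least four letters. So we can choose a letter $c$ that is
neither the inverse of the first letter of $w$ nor the last letter of $w$.
Choose a generator $x\ne c^{\pm1}$ and put $u=xc^{2p-1}$. Both $u$ and
$u^{-1}$ are windows. The word $w'=uwu^{-1}$ is reduced, it has length at
most $2L$, and $D(w')=D(w)$.

Choose a maximal family of pairwise disjoint occurrences of windows in $w'$
that includes the prefix $u$ and the suffix $u^{-1}$. This gives a
factorization
\[
  w'=s_0f_1s_1\cdots f_Ms_M
\]
in which each $s_i$ is a window and no $f_i$ has a window as a factor. The
first position of each $s_i$ is called a \emph{marker}. Distinct markers are
at least $2p$ apart.

Divide the positions of $w'$ into consecutive \emph{cells} of length $r$, and
group the cells into consecutive \emph{pages} of $G$ cells. The last cell and
the last page may be shorter. There are at most $N$ pages. A cell is
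\emph{rich} if it contains more than $p$ markers.

Consider a page with at least two rich cells. Let $s$ be the window at the
first marker of its first rich cell, and let $s'$ be the window at the last
marker of its last rich cell. Let $z$ be the factor of $w'$ strictly between
$s$ and $s'$. It lies inside the page, so $|z|\le\ell$. Take $J^+$ to be the
$p$ markers that follow the marker of $s$, and $J^-$ to be the $p$ markers
that precede the marker of $s'$. These sets lie in the two rich cells, which
gives (B1). For markers $j<j'$, the factor from $j$ to $j'$ contains the
window at $j$, which gives (B2). So $z$ is a block.

We obtain at most $N$ disjoint blocks. By Theorem~\ref{blocks}, they are
isolated by an automaton with
\[
  O\big(\Lambda(k\Lambda^2\sqrt C+rN)\big)=O(\Lambda^3L/G)
\]
states.

When the blocks are removed, $w'$ falls into factors of the form
$s_if_{i+1}\cdots f_js_j$ with $i\le j$, to which Lemma~\ref{cycles} applies.
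We count their markers. A cell that is not rich has at most $p$ markers. In a
page with a block, the rich cells have only two markers outside the block. In
a page with exactly one rich cell, that cell has at most $r/(2p)+1$ markers.
So the number of markers outside the blocks is at most
\[
  p\lceil2L/r\rceil+N\Big(\frac r{2p}+2\Big)=O\Big(\frac L{Gp}\Big).
\]
Lemma~\ref{cycles} spends $O(p\Lambda)$ states for each of them, which is
$O(\Lambda L/G)$ states in all.

The disjoint union of these automata isolates all the factors into which we
have cut $w'$. By Lemma~\ref{glue},
\[
  D(w)=D(w')=O(\Lambda^3L/G)=O(L^{14/15}\Lambda^{11/3}).
\]
This establishes our main theorem.

\begin{theorem}\label{mainthm}
  There is an absolute constant $K$ with the following property. For every
  $L\ge2$ and every nontrivial element $w$ of length at most $L$ in a free
  group of any rank, the group has an action on at most $KL^{14/15}\log^4L$
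  points in which $w$ acts nontrivially.
\end{theorem}

\section{Separating automata and lower bounds for laws}\label{laws}

The stabilizer of a point moved by $w$ is a subgroup that avoids $w$, and its
index is the size of the orbit. So Theorem~\ref{mainthm} bounds the
divisibility function.

\begin{corollary}\label{index}
  Every nontrivial element of length at most $L$ in a free group lies outside
  a subgroup of index $O(L^{14/15}\log^4L)$.
\end{corollary}

Read in the other direction, the theorem is a lower bound on the length of
laws.

\begin{theorem}\label{lawthm}
  Every law of $S_n$ or of $A_n$, in any number of variables, has length
  $\Omega(n^{15/14}/\log^5n)$. In particular, $\alpha(n)/n\to\infty$.
\end{theorem}

\begin{proof}
  Let $w$ be a law of $S_n$ of length $L$, where $n\ge2$. Then $L\ge2$ and
  $D(w)>n$, so $n<KL^{14/15}\log^4L$. If $L\ge n^2$ there is nothing to
  prove. Otherwise $\log L\le2\log n$, and we get
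  $L=\Omega(n^{15/14}/\log^{30/7}n)$. Finally, $S_{n-2}$ embeds in $A_n$, so
  a law of $A_n$ is a law of $S_{n-2}$.
\end{proof}

\begin{remark}
  In the language of identity testing, let $u$ and $v$ be distinct reduced
  words of length at most $L$. Applying Theorem~\ref{mainthm} to $uv^{-1}$
  shows that the element $u-v$ of the free group algebra is nonzero at some
  tuple of permutation matrices of dimension $O(L^{14/15}\log^4L)$. For
  positive words, Robson's bound \cite{Rob96} is stronger. The point here is
  that inverses are allowed.
\end{remark}

\begin{remark}
  The square root in Lemma~\ref{round} is what makes the argument work. The
  elementary bound of Beck and Fiala \cite{BF81} is linear in the number of
  nonzero entries of a column. It would require about $C$ counter values, and
  so cancel the whole saving. Our exponent is limited mainly by the
  conditions on $k$ in (\ref{params}), which keep the runs short enough to be
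  analysed in a random automaton. We do not know whether $\alpha(n)$ grows
  faster than every polynomial.
\end{remark}

\appendix

\section{Proof of Lemma~\ref{round}}

We use Banaszczyk's theorem in the following form.

\begin{fact}[\cite{Ban98}]\label{ban}
  Let $\mathcal K\subset\R^m$ be a closed convex set of standard Gaussian
  measure at least $1/2$. For any vectors $u_1,\ldots,u_n\in\R^m$ of
  Euclidean norm at most $1/5$, there are signs $\epsilon_i\in\{1,-1\}$ with
  $\sum_i\epsilon_iu_i\in\mathcal K$.
\end{fact}

Let $A$ have $m\le2^\Lambda$ rows and $n$ columns. We may assume that $B>0$.
Put $\tau=\sqrt{2\ln(4m)}=O(\sqrt\Lambda)$. The cube $[-\tau,\tau]^m$ has
Gaussian measure at least $1-2me^{-\tau^2/2}=1/2$. By Fact~\ref{ban}, every
set of columns of $A$ has a signed sum whose entries are at most $5B\tau$ in
absolute value.

Given $y$, choose $j$ large and $y_j\in2^{-j}\Z^n$ with
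$\|A(y-y_j)\|_\infty\le B\tau$. Suppose that $y_i\in2^{-i}\Z^n$ has been
defined for some $i\ge1$. Consider the coordinates of $y_i$ that are odd
multiples of $2^{-i}$, and choose signs as above for the corresponding
columns. Add $\pm2^{-i}$ to these coordinates according to the signs. This
gives $y_{i-1}\in2^{-(i-1)}\Z^n$ with
$\|A(y_i-y_{i-1})\|_\infty\le2^{-i}\cdot5B\tau$. The final vector $\psi=y_0$
has integer entries, and $\|A(y-\psi)\|_\infty\le6B\tau$. \qed

\end{document}
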